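# Néron–Tate heights and the area Siegel–Veech constants of all affine invariant submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van Ittersum and Sauvaget expressed the area Siegel–Veech constant of each component of a stratum of abelian differentials as a ratio of intersection numbers. We prove such a formula for every affine invariant submanifold, of any rank and any REL, together with formulas for its volume and its sum of Lyapunov exponents. The curve class involved is built from the determinant of the Néron–Tate pairing of the zeros. As an application we prove the conjectures of Chen, Möller and Sauvaget for all strata of quadratic differentials.

## 1. Introduction

### Known results

Let $\mu=(m_1,\dots,m_n)$ be positive integers with $|\mu|=\sum m_i=2g-2+n$. Let $\mathcal H(\mu)$ be the stratum of differentials $(X,\omega)$ vanishing to order $m_i-1$ at labelled points $x_i$, and put $\Sigma=\{x_1,\dots,x_n\}$. On the projectivized Hodge bundle over $\overline{\mathcal M}_{g,n}$, let $\mathcal L=\mathcal O(-1)$ and $\xi=-c_1(\mathcal L)$. Let $\psi_i$ be the cotangent classes, $\lambda$ the first Chern class of the Hodge bundle, and $\delta_0$ the divisor of curves with a non-separating node.

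The area Siegel–Veech constant $c_{\rm area}$ is normalized to be $3/\pi^2$ for tori. Van Ittersum and Sauvaget [vIS] proved that on every connected component of $\mathcal H(\mu)$,

$$c_{\rm area}=-\frac1{4\pi^2}\,\frac{\beta_i\cdot\delta_0}{\beta_i\cdot\xi},\qquad \beta_i=\xi^{2g-2}\prod_{j\ne i}m_j\psi_j. \tag{1.1}$$

This refined the theorem of Chen, Möller, Sauvaget and Zagier [CMSZ] for whole strata.

Components of strata are the basic examples of affine invariant submanifolds, that is, of $\mathrm{GL}_2^+(\mathbb R)$-orbit closures [EMM]. Beyond them, the following was known.

* Intersection formulas hold for Hurwitz spaces of torus covers [CMZ] and for eigenform loci in genus two [Ba].
* Chen, Möller and Sauvaget [CMS] conjectured formulas for the volumes and Siegel–Veech constants of all strata of quadratic differentials. They proved the first when all orders are odd, and the second for principal strata.
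* Chen, Goujard and Möller [CGM] proved the Siegel–Veech formula for all affine invariant submanifolds of REL zero.

The survey [CM] asks for a formula valid for all affine invariant submanifolds. We give one.

### New results

Let $M$ be an affine invariant submanifold of $\mathcal H(\mu)$. We replace it by its normalization, or by any connected finite unramified cover of that. Let $V\subset H^1(X,\mathbb C)$ be the image of $TM\subset H^1(X,\Sigma;\mathbb C)$. Write

$$\dim V=2r,\qquad \dim M=d=2r+k,$$

so that $r$ is the rank and $k$ is the REL. Let $\mathbb K\subset\mathbb R$ be the field of definition of $M$.

Put $N=M/\mathbb C^*$. A *model* $\overline N$ is a smooth proper Deligne–Mumford stack with projective coarse space, which contains $N$ as the complement of a normal crossing divisor $\partial N$, and to which the map to the projectivized Hodge bundle extends. Models exist by algebraicity [F2] and resolution of singularities.

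Choose integral degree-zero divisors $a_1,\dots,a_k$ supported on $\Sigma$ which restrict to a basis of the dual of $\ker(TM\to V)$. Locally choose chains $c_j$ with $\partial c_j=a_j$. The periods $z_j=\int_{c_j}\omega$, together with the coordinates of $[\omega]$ in a real symplectic basis of $V$, are coordinates on $M$. Their Lebesgue measure $\nu$ is globally defined. Put

$$\operatorname{Vol}(M)=2d\cdot\nu\{\text{area}\le1\},$$

and let $\mathbf m$ be the induced probability measure on $N$.

In §2 we define divisor classes $\vartheta_{ij}$ on $\overline N$ with coefficients in $\mathbb K$. The class $\vartheta_{ij}$ is the $V$-part of the Néron–Tate pairing of $a_i$ and $a_j$. Define the curve class

$$\boxed{\ \beta_M=\xi^{2r-2}\,\det(\vartheta_{ij})_{1\le i,j\le k}\ \in H^{2d-4}(\overline N,\mathbb R).\ }$$

Let $\Xi$ be the Chern form of $\mathcal L^{-1}$ for the area metric. For a 2-form $\eta$ on $N$, let $\eta/\Xi$ be the ratio of the restrictions of $\eta$ and $\Xi$ to Teichmüller discs.

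**Theorem A.** *For every $M$ and every model $\overline N$ the following hold.*

1. $\displaystyle\operatorname{Vol}(M)=\frac{2(2\pi i)^{2r}}{(d-1)!}\ \beta_M\cdot\xi$.
2. *For every smooth closed $(1,1)$-form $\eta$ on $\overline N$,*
$$\int_N(\eta/\Xi)\,d\mathbf m=\frac{\beta_M\cdot[\eta]}{\beta_M\cdot\xi}.$$
3. *The area Siegel–Veech constant and the sum $L$ of the top $g$ Lyapunov exponents are*
$$c_{\rm area}(M)=-\frac1{4\pi^2}\,\frac{\beta_M\cdot\delta_0}{\beta_M\cdot\xi},\qquad L(M)=-\frac{\beta_M\cdot\lambda}{\beta_M\cdot\xi}.$$
*The second formula also holds for any real sub-variation of Hodge structure of $H^1$, with $\lambda$ replaced by the first Chern class of its Hodge bundle.*

Part 2 says that $\beta_M$ represents, up to scale, Kontsevich's transverse measure [Ko] for the foliation by Teichmüller discs. Part 3 has an immediate arithmetic consequence.

**Corollary.** *The numbers $\pi^2c_{\rm area}(M)$ and $L(M)$ lie in $\mathbb K$. In particular they are rational whenever $M$ is defined over $\mathbb Q$.*

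Rationality was conjectured in [EKZ]. For strata, the class $\beta_M$ simplifies.

**Theorem B.** *Take the multi-scale compactification as model.*

1. *If $M$ is a component of $\mathcal H(\mu)$, then $\beta_M=\dfrac{|\mu|}{m_1\cdots m_n}\,\beta_i$ for every $i$.*
2. *If $M$ consists of the canonical double covers of a component of a stratum of quadratic differentials, then $\beta_M=2^k\,\xi^{2r-2}\psi_1\cdots\psi_k$. Here $\psi_1,\dots,\psi_k$ belong to the marked points of even order.*

Thus (1.1) is a special case of Theorem A, and our proof does not use it.

Let $\mathcal Q$ be a component of a stratum of non-square quadratic differentials of genus $g$ with at most simple poles. Suppose there are $k$ labelled points of even order and $s$ of odd order. Normalize the measure as in [AEZ]: use the periods over a basis of the anti-invariant lattice $H_1^-(\widehat X,\widehat\Sigma;\mathbb Z)$ of the double cover, and the area of $\widehat X$. On the incidence variety compactification $\mathbb P\overline{\mathcal Q}$, let $\zeta=c_1(\mathcal O(1))$, and let $\delta$ and $\lambda_1$ be the total boundary class and the Hodge class of the moduli space of curves.

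**Theorem C (the conjectures of [CMS] for quadratic strata).** *Put $\beta=\zeta^{2g+s-4}\psi_1\cdots\psi_k$. Then*

$$\operatorname{Vol}(\mathcal Q)=\frac{2^{k-s+3}(2\pi i)^{2g-2+s}}{(2g-3+k+s)!}\ \beta\cdot\zeta,$$

$$c_{\rm area}(\mathcal Q)=-\frac1{2\pi^2}\frac{\beta\cdot\delta}{\beta\cdot\zeta},\qquad L^+(\mathcal Q)=-2\,\frac{\beta\cdot\lambda_1}{\beta\cdot\zeta}.$$

We do not claim that $\det\vartheta$ can be replaced by $\psi$-classes for general $M$. We also do not generalize the quasimodular formula or the cylinder identity $c_i=m_ic_0$ of [vIS].

**Method.** The transverse measure is a differential form built from the derivative of the Abel–Jacobi map and an $\mathrm{Sp}_{2r}(\mathbb R)$-equivariant form. As in Hirzebruch proportionality, it is cohomologous to its invariant part, and Schur's lemma shows that this part is a determinant (§4). Products of height forms do not in general compute intersection numbers, because of height jumping [BKK]. We show that for the determinant the jump cancels wherever $\xi^{2r-2}$ can detect it (§5).

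All integrals are orbifold integrals, and local arguments take place in orbifold charts. We use $d^c=i(\bar\partial-\partial)$.

## 2. Height classes and the boundary

We use the following facts [AEM, Wr, F1]. The local system $V$ is the complexification of a symplectic sub-variation of Hodge structure $V_{\mathbb R}$ of $H^1$. Up to isogeny, the Jacobian has a factor with real multiplication by $\mathbb K$, and $V$ is an eigenspace. Hence the orthogonal projector onto $V$ has the form $\sum\kappa_\alpha\phi_\alpha$, with $\kappa_\alpha\in\mathbb K$ and $\phi_\alpha$ endomorphisms of the family of Jacobians.

### Height forms

There is a unique $b_j\in V_{\mathbb R}^*$ with $b_j(\eta)=\int_{c_j}\eta$ for all $\eta\in V^{1,0}$. In particular $z_j=b_j(\omega)$. Changing $c_j$ adds a flat section to $b_j$. So $db_j$ is a global closed 1-form on $N$ with values in $V_{\mathbb R}^*$.

For a flat symplectic basis $e_\alpha,f_\alpha$ of $V_{\mathbb R}$, put

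$$\theta_{ij}=\sum_\alpha\big(db_i(e_\alpha)\wedge db_j(f_\alpha)-db_i(f_\alpha)\wedge db_j(e_\alpha)\big). \tag{2.1}$$

Let $\omega_\alpha=e_\alpha+\sum Z_{\alpha\alpha'}f_{\alpha'}$ be the normalized basis of $V^{1,0}$. Put $Y=\operatorname{Im}Z$ and $y_j=(\operatorname{Im}\int_{c_j}\omega_\alpha)_\alpha$. The vector of 1-forms $\sigma_j=(db_j(\omega_\alpha))_\alpha$ has type $(1,0)$, and direct calculation gives

$$\theta_{jj}=i\,\sigma_j^TY^{-1}\wedge\bar\sigma_j\ \ge0,\qquad\theta_{ij}=dd^c\big(y_i^TY^{-1}y_j\big). \tag{2.2}$$

Let $\mathcal P$ be the Poincaré bundle on the square of the Jacobian, with its canonical metric and with the sign that makes it positive on the diagonal. Its Chern form is the intersection pairing of the differentials of the real coordinates on the two factors. Therefore $\theta_{ij}$ is the Chern form of

$$\sum_\alpha\kappa_\alpha\,\big(\phi_\alpha[a_i],[a_j]\big)^*\mathcal P .$$

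By Lear's theorem (see [Ha] or [HdJ, §2]) and bilinearity, each of these bundles extends uniquely to a $\mathbb Q$-line bundle on $\overline N$ whose metric is continuous away from the singular locus of $\partial N$. We define $\vartheta_{ij}$ as the same $\mathbb K$-linear combination of the classes of these extensions.

Thus there are smooth real $(1,1)$-forms $\theta^0_{ij}$ on $\overline N$ representing $\vartheta_{ij}$, and functions $u_{ij}$, with

$$\theta_{ij}=\theta_{ij}^0+dd^cu_{ij}\quad\text{on }N. \tag{2.3}$$

Each $u_{ij}$ is continuous away from the singular locus of $\partial N$. This property characterizes $\vartheta_{ij}$. We write $\theta,\theta^0,u,\vartheta$ for the corresponding symmetric matrices.

### Local structure at the boundary

The model carries a family of stable curves. We recall standard facts on its degenerating Hodge structure [Sch].

Since $V$ is a direct summand of $H^1$, the bundle $V^{1,0}$ extends to a direct summand $\mathbb F\supset\mathcal L$ of the Hodge bundle. The Deligne extension of $V$ is an extension of $\mathbb F^*$ by $\mathbb F$. It has nilpotent residues, so its real Chern classes vanish [EV, Appendix B]. Hence

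$$c(\mathbb F)\,c(\mathbb F^*)=1. \tag{2.4}$$

For $p\in\overline N$, let $\tau(p)$ be the dimension of the subspace of $V^*$ spanned by the vanishing cycles of $X_p$. If $j$ vanishing cycles are independent on $V$, then the residues at the corresponding nodes map $\mathbb F_p$ onto $\mathbb C^j$. This is the surjectivity of $F^1\to\mathrm{Gr}^W_2$ in the limit mixed Hodge structure.

The smoothing parameter of each node is a unit times a monomial in the boundary coordinates. So $\{\tau>0\}$ is a union of components of $\partial N$, and

$$U=\{\tau\le1\}$$

is Zariski open. In the next lemma, "smooth" means smooth across the boundary.

**Lemma 2.1.** *Near a point with $\tau=0$, the objects $b_j$, $\theta$ and $u$ are smooth. Near a point with $\tau=1$, let $q_l=0$ be the branches of $\{\tau>0\}$. There are constants $n_l>0$ and vectors $\mathbf s_l\in\mathbb R^k$ such that, with $t_l=-n_l\log|q_l|$,*

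$$u=\frac{\mathbf v\mathbf v^T}{t}-\sum_lt_l\,\mathbf s_l\mathbf s_l^T+\text{smooth},$$

*where $t=\sum_lt_l+\text{smooth}$ and $\mathbf v=\sum_lt_l\mathbf s_l+\text{smooth}$.*

*Proof.* Let $\gamma_e$ and $\epsilon_e$ be the vanishing cycle and the smoothing parameter of a node $e$. For a relative cycle $c$ and a holomorphic section $\eta$ of the Hodge bundle, the Picard–Lefschetz formula gives

$$\int_c\eta=\frac1{2\pi i}\sum_e(\gamma_e\cdot c)\,\log\epsilon_e\int_{\gamma_e}\eta+\text{holomorphic}.$$

If $\tau=0$, it follows that $Z$ and the $y_j$ are smooth. The limit Hodge structure on $V$ is pure, so $Y>0$ in the limit.

If $\tau=1$, choose the symplectic basis so that the vanishing cycles annihilate all basis vectors except $e_1$. The polarization of $\mathrm{Gr}_1^W$ shows that the $\omega_\alpha$ extend to a frame of $\mathbb F$, and that the block $(Y_{\alpha\alpha'})_{\alpha,\alpha'\ge2}$ is positive definite in the limit. Only $\omega_1$ has nonzero periods over vanishing cycles, and these periods are real constants. So logarithms occur only in $Y_{11}$ and in the first entries of the $y_j$.

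For a boundary coordinate $q$, the coefficient of $-\log|q|$ in $Y_{11}$ is

$$\frac1{2\pi}\sum_e\operatorname{ord}_q(\epsilon_e)\Big(\int_{\gamma_e}\omega_1\Big)^2.$$

It is positive exactly for the branches of $\{\tau>0\}$. When it vanishes, $\log|q|$ does not occur in the $y_j$ either. Taking the Schur complement of the lower block gives $y_i^TY^{-1}y_j=v_iv_j/t+\text{smooth}$, with $t$ and $\mathbf v$ as stated.

The proposed expression for $u$, which is zero if $\tau=0$, is locally bounded near smooth points of $\partial N$. By (2.2) and (2.3), its difference from $u$ is a smooth function plus a pluriharmonic function on $N$. The latter is locally bounded outside codimension two, so it extends smoothly. ∎

**Lemma 2.2.** *The class $\xi^{2r-2}$ is represented by a smooth closed form with compact support in $U$.*

*Proof.* Let $S$ be an irreducible component of $\overline N\setminus U$. Choose a smooth projective $S'$ surjecting onto $S$ over which the generic nodes and their branches are labelled. The residues at two suitable nodes give a surjection $\mathbb F\to\mathcal O^2$ on $S'$. Let $\epsilon_1,\dots,\epsilon_{r-2}$ be the Chern roots of its kernel.

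Since $\mathcal L\subset\mathbb F$, we have $\xi^2\prod(\xi+\epsilon_j)=0$. Multiplying by $\prod(\xi-\epsilon_j)$ and using (2.4) gives $\xi^{2r-2}=0$ on $S'$.

A class of degree $j$ on $\overline N\setminus U$ that vanishes on every such $S'$ has weight less than $j$ [De, 8.2.5]. The cohomology of $\overline N$ is pure. By strictness, $\xi^{2r-2}$ restricts to zero on $\overline N\setminus U$. It therefore comes from $H_c^*(U)$. ∎

## 3. Integration by parts on $N$

Let $h(\eta)=\frac i2\int\eta\wedge\bar\eta$, so that $\Xi=\frac i{2\pi}\partial\bar\partial\log h(\omega)$. Let $\Lambda$ be the first Chern form of the Hodge bundle for $h$. Fix a Kähler form $\Omega_0$ on $\overline N$.

Let $\rho\ge2$ be minus the logarithm of a smooth norm of the canonical section of $\mathcal O(\partial N)$. On the Hodge bundle, $h$ lies between $C^{-1}$ and $C\rho$ times a smooth metric, because the collar at a node $e$ contributes $O(|\log|\epsilon_e||)$. Consequently:

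$$\Xi\text{ and }\Lambda\text{ differ from smooth representatives of }\xi\text{ and }\lambda\text{ by }dd^c\text{ of functions that are }O(\log\rho). \tag{3.1}$$

For a local holomorphic section $\omega$ of $\mathcal L$, write $\nabla\omega\equiv\sigma'+\sigma''$ modulo $\omega$. Here $\sigma'$ takes values in the orthogonal complement of $\omega$ in $V^{1,0}$, and $\sigma''$ takes values in $V^{0,1}$. As Hermitian forms, up to one common positive factor,

$$\Xi=\frac{\|\sigma'\|^2-\|\sigma''\|^2}{h(\omega)},\qquad\Lambda\ge\frac{\|\sigma''\|^2}{h(\omega)},$$

where the norms are Hodge norms. The inequality is the usual curvature formula for the Hodge bundle. Therefore

$$\Omega=\Omega_0+\Xi+2\Lambda+\sum_j\theta_{jj}$$

is a Kähler form on $N$ with $\Omega\ge\Omega_0$.

Call a form *bounded* if its $\Omega$-norm is bounded, using Hodge norms on coefficients. By the formulas above and (2.2), the following are bounded:

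* smooth forms on $\overline N$;
* the forms $\Xi$, $\Lambda$, $db_j$ and $\theta_{ij}$;
* the derivative of the local period map $[\omega]:N\to\mathbb P(V)$.

**Lemma 3.1.** *The volume of $(N,\Omega)$ is finite. Moreover:*

*(a) If $\Gamma$ and $d\Gamma$ are bounded and $d\Gamma$ has top degree, then $\int_Nd\Gamma=0$.*

*(b) If $f=O(\log\rho)$, $dd^cf$ is bounded, and $S$ is a bounded closed $(d-2,d-2)$-form, then $\int_Ndd^cf\wedge S=0$.*

*Proof.* For finiteness we use a standard truncation argument (cf. [BEGZ]). Each $u_{jj}$ is $\theta_{jj}^0$-plurisubharmonic on $N$ and locally bounded outside codimension two. So it extends to a quasi-plurisubharmonic function on $\overline N$, and is bounded above.

Together with (3.1), this shows that $\Omega$ is a smooth form plus $dd^c\varphi$, with $\varphi\le C\log\rho$. The form $dd^c\rho$ extends smoothly to $\overline N$. So for some $A$ we have $\Omega\le A\Omega_0+dd^c(\varphi-\rho)$ on $N$, and $\varphi-\rho\to-\infty$ at the boundary.

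The regularized maximum of $\varphi-\rho$ and $-j$ is a smooth $A\Omega_0$-plurisubharmonic function on $\overline N$. Hence

$$\int_{\varphi-\rho>1-j}\Omega^{d-1}\le\int_{\overline N}(A\Omega_0)^{d-1}$$

for all $j$, and the volume is finite.

The function $\rho$ is proper on $N$, and its $\Omega$-Laplacian is bounded. Thus

$$\int_{\rho\le2R}|d\rho|^2=\int_N(2R-\rho)_+\,\Delta_\Omega\rho=O(R).$$

Let $\chi$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(\rho/R)$. Then $\int|d\chi_R|^2$ and $\int|dd^c\chi_R|$ are both $O(1/R)$. It follows that

$$\int\chi_R\,d\Gamma=-\int d\chi_R\wedge\Gamma=O(R^{-1/2}),$$

$$\int\chi_R\,dd^cf\wedge S=\int f\,dd^c\chi_R\wedge S=O(R^{-1}\log R).$$

Letting $R\to\infty$ proves (a) and (b). ∎

## 4. The transverse measure is cohomologous to a determinant

Let $G=\mathrm{Sp}(V_{\mathbb R})$. The local period maps take values in

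$$\mathcal D=\{[\omega]\in\mathbb P(V):h(\omega)>0\}=G/(\mathrm U(1)\times\mathrm{Sp}_{2r-2}(\mathbb R)).$$

The form $\Xi$ is pulled back from an invariant form on $\mathcal D$, which we denote by the same letter.

Sending $\omega$ to the span of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ fibres $\mathcal D$ over the space $G/(\mathrm{SL}_2(\mathbb R)\times\mathrm{Sp}_{2r-2}(\mathbb R))$ of symplectic planes. The fibres are hyperbolic discs, on which $\Xi$ is negative, and Teichmüller discs map to these fibres.

The base has dimension $4r-4$ and carries an invariant volume form. Let $\Phi$ be its pullback to $\mathcal D$, scaled so that $\Xi\wedge\Phi=\Xi^{2r-1}$. On $N$ define

$$\varpi_j=\frac i2\,\frac{db_j(\omega)\wedge db_j(\bar\omega)}{h(\omega)},\qquad T=\Phi\wedge\varpi_1\wedge\dots\wedge\varpi_k.$$

**Lemma 4.1.** *For every 2-form $\eta$ on $N$,*

$$\frac{2(2\pi i)^{2r}}{(2r-1)!}\ \eta\wedge T=\operatorname{Vol}(M)\,(\eta/\Xi)\,d\mathbf m.$$

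*Proof.* We first take $\eta=\Xi$. For minimal strata this is the computation of [Sa].

At a given point normalize $h(\omega)=1$. Choose linear coordinates on $V$ with $\omega=(1,0,\dots,0)$ and $h=\sum\pm|w_\alpha|^2$, where there are $r$ minus signs. In symplectic coordinates $h$ has eigenvalues $\pm\frac12$, so

$$\nu=4^r\prod d^2w_\alpha\prod d^2z_j.$$

Use the slice $w_1=1$ as a chart of $N$. Integration over the scaling parameter $\varsigma$ contributes $2d\int_{|\varsigma|\le1}|\varsigma|^{2d-2}d^2\varsigma=2\pi$. At our point,

$$\Xi^{2r-1}=(-1)^r(2r-1)!\,\pi^{1-2r}\prod_{\alpha\ge2}d^2w_\alpha.$$

Since $dz_j=db_j(\omega)+b_j(d\omega)$, we may replace $d^2z_j$ by $\varpi_j$ after wedging with this form. This proves the case $\eta=\Xi$.

Along a $\mathrm{GL}_2^+(\mathbb R)$-orbit we have $\dot\omega=A\omega+B\bar\omega$ and $\dot z_j=Az_j+B\bar z_j$, with the same scalars $A,B$. As $b_j$ is real, $\dot z_j=b_j(\dot\omega)$. So $db_j(\omega)$ and its conjugate vanish on vectors tangent to Teichmüller discs. Contraction with such a vector also kills $\Phi$, and hence kills $T$.

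The degree of $T$ is $\dim_{\mathbb R}N-2$. Therefore $\eta\wedge T=(\eta/\Xi)\,\Xi\wedge T$. ∎

**Proposition 4.2.** *The form $T$ is bounded, and there is a bounded form $\Gamma$ on $N$ with*

$$T=\frac{(2r-1)!}{(d-1)!}\ \Xi^{2r-2}\wedge\det\theta+d\Gamma.$$

*Proof.* **Step 1: equivariant forms.** Let $E$ be a finite-dimensional complex representation of $G$. The $G$-equivariant $E$-valued forms on $\mathcal D$ form the relative Lie algebra complex of the pair $(\mathfrak{sp}_{2r},\mathfrak{gl}_1\oplus\mathfrak{sp}_{2r-2})$ with coefficients in $E$ [BW, Chapter I].

This complex depends only on the complexified pair. So it is also the complex of equivariant forms on the compact space

$$\mathrm{Sp}(r)/(\mathrm U(1)\times\mathrm{Sp}(r-1))=\mathbb{CP}^{2r-1}.$$

Averaging over $\mathrm{Sp}(r)$ shows that its cohomology is $H^*(\mathbb{CP}^{2r-1})\otimes E^G$.

In particular the complex is acyclic if $E^G=0$. For $E=\mathbb C$, the cohomology in degree $4r-4$ is one-dimensional, and the nonzero top form $\Xi\wedge\Phi=\Xi^{2r-1}$ is not exact in the complex. Hence $\Phi-\Xi^{2r-2}$ is the differential of an invariant form.

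Now take $E=(V\otimes V)^{\otimes k}$. Put $P=\frac i{2h(\omega)}\,\omega\otimes\bar\omega$, and let $\Pi$ be its skew-symmetric part. The tensor $\Pi$ depends only on the real plane spanned by $\omega$. So $\Phi\otimes\Pi^{\otimes k}$ is pulled back from a form of top degree on the base, and is closed.

Let $\mathbf w$ be the component of $\Pi^{\otimes k}$ in $E^G$. It is constant, by equivariance. Splitting $E$ into $E^G$ and its invariant complement, we obtain an equivariant form $\Gamma_0$ with

$$\Phi\otimes\Pi^{\otimes k}=\Xi^{2r-2}\otimes\mathbf w+d\Gamma_0. \tag{4.1}$$

**Step 2: transfer to $N$.** Equivariant forms pull back to global forms on $N$ with values in the flat bundle $E$. These pullbacks are bounded. Indeed, $G$ acts transitively on pairs consisting of a polarized Hodge structure on $V_{\mathbb R}$ and a line in $V^{1,0}$. So an equivariant form has the same Hodge norm at every such pair, and the derivative of the period map is bounded.

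Contract (4.1) with the closed bounded $E^*$-valued form

$$\mathsf b:\ \bigotimes_j(v_j\otimes v_j')\longmapsto db_1(v_1)\wedge db_1(v'_1)\wedge\dots\wedge db_k(v_k)\wedge db_k(v'_k).$$

The left side becomes $T$, and $d\Gamma_0$ becomes the differential of a bounded form. It remains to compute $\mathsf b(\mathbf w)$.

**Step 3: the invariant part.** The form $\mathsf b$ is skew in each pair $(v_j,v_j')$. So we may replace $\mathbf w$ by the invariant component of $P^{\otimes k}$.

Identify $v\otimes v'$ with the endomorphism $x\mapsto(\int x\wedge v')\,v$ of $V$. Then $P$ is a projector of rank one, and the identity is $\sum(e_\alpha\otimes f_\alpha-f_\alpha\otimes e_\alpha)$. Thus $P^{\otimes k}$ is an endomorphism of $\operatorname{Sym}^kV$ of trace one.

The representation $\operatorname{Sym}^kV$ is irreducible of dimension $\binom{d-1}k$. By Schur's lemma, the invariant component of $P^{\otimes k}$ is

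$$\binom{d-1}k^{-1}\frac1{k!}\sum_{\pi\in\mathfrak S_k}\pi=\frac{(2r-1)!}{(d-1)!}\sum_{\pi\in\mathfrak S_k}\pi.$$

Reordering the 1-forms and using (2.1) gives $\mathsf b(\pi)=\operatorname{sgn}(\pi)\prod_j\theta_{j,\pi(j)}$. The sum of these terms is $\det\theta$. ∎

## 5. From integrals to intersection numbers

Let $\mathsf D$ be the mixed discriminant: the symmetric $k$-linear form on $k\times k$ matrices with $\mathsf D(A,\dots,A)=\det A$. We write $A^{[j]}$ for $j$ copies of $A$.

If several arguments of $\mathsf D$ are rank-one matrices $\mathbf x\mathbf y^T$, then $\mathsf D$ is alternating in the vectors $\mathbf x$. This is because $\det(A+\mathbf x\mathbf y^T)$ is an affine function of $\mathbf y$.

**Proposition 5.1.** *If $\gamma$ is a smooth closed $(4r-2)$-form with compact support in $U$, then*

$$\int_N\gamma\wedge\det\theta=[\gamma]\cdot\det\vartheta.$$

*Proof.* We have $\det\theta-\det\theta^0=d\Upsilon$, where

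$$\Upsilon=\sum_{j=0}^{k-1}\mathsf D\big(d^cu,\ \theta^{[j]},\ (\theta^0)^{[k-1-j]}\big).$$

By Lemma 2.1, $\Upsilon$ is smooth where $\tau=0$. Define $\rho'$ like $\rho$, but for the divisor $\{\tau>0\}$, and put $\chi'_R=\chi(\rho'/R)$.

The form $\gamma\wedge d\Upsilon$ is bounded, hence integrable. By Stokes' theorem, it suffices to show that $d\chi_R'\wedge\Upsilon\to0$ in $L^1$ near each point with $\tau=1$. In this proof, norms and the symbol $O(1)$ refer to a *smooth* metric on $\overline N$.

Use Lemma 2.1 on a small neighbourhood, where all $t_l$ are large. The vectors $\mathbf x_l=\mathbf s_l-\mathbf v/t$ are $O(1)$, and

$$\sum_lt_l\,\mathbf x_l=O(1). \tag{5.1}$$

Differentiating the formula for $u$ gives

$$d^cu=-\sum_l\mathbf x_l\mathbf x_l^T\,d^ct_l+O(1),\qquad\theta_{ij}=\frac{\alpha_i\wedge\alpha'_j+\alpha_j\wedge\alpha'_i}t+O(1),$$

where

$$\alpha=d\mathbf v-\frac{\mathbf v}t\,dt=\sum_l\mathbf x_l\,dt_l+O(1),\qquad\alpha'=d^c\mathbf v-\frac{\mathbf v}t\,d^ct=\sum_l\mathbf x_l\,d^ct_l+O(1).$$

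Also $d\chi'_R=R^{-1}\big(\sum_lO(1)\,dt_l+O(1)\big)$. On its support, both $t$ and $\sum t_l$ are comparable to $R$.

Expand $d\chi_R'\wedge\Upsilon$ using these expressions, and consider one term. Let $m$ be the number of factors $\theta$ from which the part with denominator $t$ was taken. The term has a coefficient $K=O(R^{-m-1})$, and it contains at most $2m+2$ of the singular forms $dt_l,d^ct_l$. Let $I$ be the set of indices $l$ for which both forms occur. Then $|I|\le m+1$.

The forms $dt_l$ and $d^ct_l$ have size comparable to $|q_l|^{-1}$. The area element in the variable $q_l$ is a constant times $|q_l|^2\,dt_l\,d\arg q_l$. So the $L^1$-norm of the term is at most

$$C\int_{0\le t_l\le CR}\sup|K|\ \prod_{l\notin I}e^{-t_l/n_l}\ \prod_ldt_l, \tag{5.2}$$

where the supremum is over the remaining variables. If $|I|\le m$, this is $O(1/R)$.

Suppose $|I|=m+1$. Then all $2m+2$ possible singular forms occur, and all have indices in $I$. Hence $m+1$ arguments of $\mathsf D$ are matrices $\mathbf x_l\mathbf x_{l'}^T$ with $l,l'\in I$. By the alternating property,

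$$|K|\le CR^{-m-1}\,|\mathbf x_I|,\qquad\text{where }\mathbf x_I=\bigwedge_{l\in I}\mathbf x_l.$$

For $l_0\in I$, wedge (5.1) with the vectors $\mathbf x_l$ for $l\in I\setminus\{l_0\}$. This gives

$$t_{l_0}|\mathbf x_I|\le C\Big(1+\sum_{l\notin I}t_l\Big).$$

The same inequality is trivial for $l_0\notin I$. Summing over all $l_0$ yields $|\mathbf x_I|\le CR^{-1}(1+\sum_{l\notin I}t_l)$. So (5.2) is $O(1/R)$ in this case too. ∎

### Proof of Theorem A, except for the formula for $c_{\rm area}$

Let $\eta=\eta_0+dd^cf$ be a bounded $(1,1)$-form, with $\eta_0$ smooth and closed on $\overline N$ and $f=O(\log\rho)$. Lemma 4.1, Proposition 4.2 and Lemma 3.1(a) give

$$\operatorname{Vol}(M)\int_N(\eta/\Xi)\,d\mathbf m=\frac{2(2\pi i)^{2r}}{(d-1)!}\int_N\eta\wedge\Xi^{2r-2}\wedge\det\theta.$$

By (3.1) and Lemma 3.1(b), we may replace $\eta$ and the factors $\Xi$ on the right, one at a time, by smooth representatives. By Lemmas 2.2 and 3.1(a), we may then replace the representative of $\xi^{2r-2}$ by one with compact support in $U$. Proposition 5.1 now gives

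$$\operatorname{Vol}(M)\int_N(\eta/\Xi)\,d\mathbf m=\frac{2(2\pi i)^{2r}}{(d-1)!}\ \beta_M\cdot[\eta_0]. \tag{5.3}$$

Taking $\eta=\Xi$ proves part 1. Taking $\eta$ smooth proves part 2.

The Kontsevich–Forni formula (see [EKZ, §3]) says that $L=-\int_N(\Lambda/\Xi)\,d\mathbf m$. It holds likewise for a real sub-variation, with the Chern form $\Lambda'$ of its Hodge bundle. We have $0\le\Lambda'\le\Lambda$, and (3.1) holds for $\Lambda'$ as well. So (5.3) gives the formulas for sums of Lyapunov exponents. ∎

## 6. The Siegel–Veech constant

The coefficient of order $m_i-1$ of $\omega$ at $x_i$ is a section $s_i$ of a line bundle of class $\xi+m_i\psi_i$ on $\overline N$. It does not vanish on $N$. Call a boundary divisor *vertical* if some $s_i$ vanishes on it.

**Lemma 6.1.** *If $D$ is vertical, then $\beta_M\cdot D=0$.*

*Proof.* Let $\ell$ be the length of the shortest saddle connection on the surface of area one. We first show that $\|s_i\|\ge c\,\ell$ for a smooth norm and some $c>0$.

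Work near a point of $\overline N$. Choose a fibrewise coordinate $w$ at $x_i$ such that the disc $|w|\le1$ contains no node and no other marked point. The hyperbolic injectivity radius of $X\setminus\Sigma$ along $|w|=1$ is locally bounded below.

The flat disc of radius $\ell/2$ around $x_i$ is the image of an injective holomorphic map $f$ from the unit disc, with $f^*\omega=\frac\ell2\,d(z^{m_i})$. It contains no other marked point. By the Schwarz lemma, the essential loops $f(\{|z|=\epsilon\})$ have hyperbolic length at most $2\pi/|\log\epsilon|$. So they miss the circle $|w|=1$ for all $\epsilon\le\epsilon_0$, with $\epsilon_0$ uniform.

Hence $f$ maps $\{|z|\le\epsilon_0\}$ into $\{|w|<1\}$, and $|(w\circ f)'(0)|\le1/\epsilon_0$. The leading coefficient of $\omega$ in the coordinate $w$ therefore has absolute value at least $c\,\ell$. A local generator of $\mathcal L$ has area bounded below, so the claim follows.

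Let $\rho_D$ be minus the logarithm of a smooth norm of the canonical section of $\mathcal O(D)$. The claim gives $|\rho_D|\le C(1+|\log\ell|)$. The Siegel–Veech formula gives $\mathbf m\{\ell<\epsilon\}=O(\epsilon^2)$ [EM]. So $\rho_D$ is integrable.

The form $dd^c\rho_D$ extends smoothly and represents a nonzero multiple of $[D]$. By Theorem A(2), it suffices to show that $\int\Delta\rho_D\,d\mathbf m=0$, where $\Delta$ is the hyperbolic Laplacian along Teichmüller discs. The function $\Delta\rho_D$ is integrable by Lemma 4.1, since $T$ is bounded.

Let $\phi$ be a smooth compactly supported function of integral one on $\mathrm{SO}(2)\backslash\mathrm{SL}_2(\mathbb R)$. For every surface $x$ of area one,

$$\int\phi(g)\,(\Delta\rho_D)(gx)\,dg=\int(\Delta\phi)(g)\,\rho_D(gx)\,dg.$$

Integrate over $x$, using Fubini's theorem and the invariance of the measure. The result is $\int\Delta\rho_D\,d\mathbf m=\int\Delta\phi\,dg\cdot\int\rho_D\,d\mathbf m=0$. ∎

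Consider a point of $\overline N$ outside the vertical divisors. There the section $\omega$ of the dualizing sheaf has $2g-2$ zeros at the marked points, and it is not identically zero on any marked component. By stability, the dualizing sheaf has positive degree on each unmarked component. Its total degree is $2g-2$, so $\omega$ has no other zeros. In particular all residues are nonzero, and all nodes are non-separating.

So, outside the vertical divisors, the relative dualizing sheaf of the family $\pi$ of curves is

$$\omega_\pi=\pi^*\mathcal L\Big(\sum_i(m_i-1)x_i\Big).$$

This gives $m_i\psi_i=-\xi$ and $\pi_*\big(c_1(\omega_\pi)^2\big)=-12\kappa_\mu\,\xi$, where $\kappa_\mu=\frac1{12}\sum(m_i-1/m_i)$. Mumford's formula $12\lambda=\pi_*\big(c_1(\omega_\pi)^2\big)+\delta$ then yields, on $\overline N$,

$$12\lambda=-12\kappa_\mu\,\xi+\delta_0+(\text{vertical divisors}).$$

Intersecting with $\beta_M$ and using Lemma 6.1 gives

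$$12(L-\kappa_\mu)=-\frac{\beta_M\cdot\delta_0}{\beta_M\cdot\xi}.$$

By [EKZ, Theorem 1], $L=\kappa_\mu+\frac{\pi^2}3c_{\rm area}$. The regularity hypothesis of that theorem always holds [AMY], and forgetting regular marked points changes none of its terms. This completes the proof of Theorem A. ∎

## 7. Strata

Let $M$ be a component of an abelian stratum, or a component of the space of canonical double covers of a quadratic stratum with all preimages of marked points labelled. Let $\mathcal A$ be the real span of the $a_j$, chosen as follows.

* In the abelian case, $V=H^1$ and $a_j=x_j-x_n$ for $j<n$.
* In the quadratic case, $V$ is anti-invariant under the deck involution $\iota$, and $2r=2g-2+s$. We take $a_j=x_j^+-x_j^-$, where $x_j^\pm$ lie over the $j$-th point of even order.

The multi-scale compactification is a model; see [BCGGM, CoMZ], and [CCM] for projectivity. Its boundary divisors are of two kinds.

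* On a *horizontal* divisor, the generic curve has one node, at which $\omega$ has simple poles. In the quadratic case the base curve has one node, and the cover has two such nodes exchanged by $\iota$.
* On the remaining divisors, the generic curve has two levels, and every node joins the two levels. The form $\omega$ is holomorphic on the top level and zero on the lower level. After one common rescaling, it converges on the lower level to a meromorphic form $\omega_{\rm low}$, with poles at the nodes and the prescribed orders at the marked points. These are the vertical divisors of §6.

### The height classes

For $a,a'\in\mathcal A$ put $\Psi(a,a')=\sum_xa(x)a'(x)\psi_x$, and extend $\vartheta$ bilinearly to $\mathcal A$.

The derivative of the Abel–Jacobi image of $a$ lies entirely in the $V$-part. So $\vartheta$ is the full Néron–Tate pairing, which on $N$ is the dual of the Deligne pairing. By [HdJ, Theorem 2.2], its Lear extension over a curve is obtained by first adding fibral divisors to $a$ and $a'$, so that they have degree zero on every component of every fibre. Applying this to curves transverse to the boundary gives

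$$\vartheta=\Psi-\sum_DB_D\,[D]. \tag{7.1}$$

Here $B_D$ is a symmetric bilinear form on $\mathcal A$. It satisfies $B_D(a,\cdot)=0$ whenever $a$ has degree zero on every component of the generic curve over $D$.

**Lemma 7.1.** *If $D$ is horizontal, then $B_D=0$.*

*Proof.* In the abelian case the curve is irreducible, by the residue theorem.

In the quadratic case it suffices to show that $\iota$ preserves every component $C$ of the cover. Suppose it does not. If the base curve is reducible, then $C$ contains exactly one pole of $\omega$, and this pole is simple. If the base curve is irreducible, then both nodes join $C$ to $\iota C$. Since $\iota^*\omega=-\omega$, the two residues on $C$ are then equal and nonzero. Both cases contradict the residue theorem. ∎

For a vertical divisor $D$, let $W\subset\mathcal A$ be the space of divisors that are supported on the lower level and have degree zero on each component. Then $B_D(W,\cdot)=0$.

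**Lemma 7.2.** *Let $D$ be vertical, with $\xi^{2r-2}[D]\ne0$. Then:*

*(a) $W\neq0$, and $[D]$ annihilates every product of $\dim W$ classes $\psi_x$ of marked points on the lower level.*

*(b) $\xi^{2r-2}[D]\,\vartheta(a,a')=0$ for all $a\in W$ and $a'\in\mathcal A$.*

*Proof.* Pass to a generically finite cover of $D$ on which the components are labelled. The holomorphic forms on the top level (the anti-invariant ones, in the quadratic case) form a subbundle $\mathbb F'\subset\mathbb F$ containing $\mathcal L$. Let $r'$ be its rank. Mumford's relation gives $c(\mathbb F')c(\mathbb F'^*)=1$. As in Lemma 2.2, it follows that $\xi^{2r'}=0$ on $D$.

The hypothesis therefore forces $r'=r$. So at a generic $p\in D$, every element of $\mathbb F_p$ vanishes on the lower level and has no residues. Hence $\tau(p)=0$ and $V=\mathbb F_p\oplus\overline{\mathbb F_p}$.

(a) A closed curve in the lower level that avoids the nodes annihilates $\mathbb F_p$. Being real, it annihilates $V$. So its $\omega$-period vanishes on nearby fibres, and $\omega_{\rm low}$ is exact.

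The relative periods of $\omega_{\rm low}$ are therefore determined by a linear functional on $W$. Periods are local coordinates on meromorphic strata, so the lower levels with their differentials move in a family of dimension at most $\dim W$. Rescaling the differential does not change the curve. Thus the lower-level pointed curves move in a family of dimension at most $\dim W-1$. The classes $\psi_x$ in question are pulled back from the closure of that family. This proves (a).

(b) Represent $a\in W$ by a chain in the lower level that avoids the nodes. The corresponding functional $b$ vanishes along the open stratum of $D$. So $\theta(a,a')$, which is smooth there by Lemma 2.1, restricts to zero on that stratum. In other words, $\theta^0(a,a')=-dd^cu(a,a')$ on it.

Let $\widetilde D$ be the normalization of $D$. Consider a point of $\widetilde D$ over $U$ that lies on exactly one other boundary branch. At most one variable $t_l$ occurs in Lemma 2.1 there, so $u$ is bounded near this point. By removal of singularities, $u(a,a')$ extends smoothly to the whole preimage of $U$ in $\widetilde D$.

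So $\theta^0(a,a')$ is exact on that preimage. By Lemma 2.2, $\xi^{2r-2}\vartheta(a,a')$ vanishes on $\widetilde D$. Pushing forward proves (b). ∎

### Proof of Theorem B

By (7.1),

$$\det\Psi-\det\vartheta=\sum_D[D]\sum_{j=0}^{k-1}\mathsf D\big(B_D,\ \Psi^{[j]},\ \vartheta^{[k-1-j]}\big).$$

Multiply by $\xi^{2r-2}$. By Lemma 7.1, only the divisors of Lemma 7.2 can contribute.

For such a divisor, compute $\mathsf D$ in a basis of $\mathcal A$ that begins with a basis of $W$. This changes it only by a nonzero constant. Each monomial takes exactly one entry from each of the first $\dim W$ rows. If one of these entries comes from $B_D$, it is zero. If one comes from $\vartheta$, the monomial contributes zero by (b). If all come from $\Psi$, it contributes zero by (a). Hence

$$\beta_M=\xi^{2r-2}\det\Psi.$$

In the quadratic case $\Psi=\operatorname{diag}(2\psi_1,\dots,2\psi_k)$, which proves part 2.

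In the abelian case $\det\Psi=\sum_i\prod_{j\ne i}\psi_j$, so

$$\beta_M=\frac1{m_1\cdots m_n}\sum_im_i\beta_i.$$

It remains to show that $\beta_i=\beta_l$ for all $i\ne l$. We have

$$\beta_i-\beta_l=\xi^{2g-2}\,[\operatorname{div}s_l-\operatorname{div}s_i]\prod_{j\ne i,l}m_j\psi_j.$$

Along a vertical divisor $D$, the order of $s_j$ depends only on the level of $x_j$. So $D$ occurs only if exactly one of $x_i,x_l$ lies on the lower level. The product then contains the $\psi$-classes of all lower-level marked points but one. There are at least $\dim W$ of these, so the contribution vanishes by Lemma 7.2(a). ∎

### Proof of Theorem C

Let $M$ be the space of labelled double covers of $\mathcal Q$. If it is disconnected, we apply Theorems A and B to each component and add. The orbifold degree of $M\to\mathcal Q$ is $2^k$, and that of $N\to\mathbb P\mathcal Q$ is $2^{k-1}$. The class $\zeta$ pulls back to $2\xi$, and $\psi_j$ pulls back to the class at $x_j^\pm$.

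We first compare the measures, using the exact sequence

$$0\to H_1^-(\widehat X,\mathbb Z)\to H_1^-(\widehat X,\widehat\Sigma;\mathbb Z)\xrightarrow{\ \partial\ }\bigoplus_j\mathbb Za_j.$$

Suppose $s>0$. The intersection form on $H_1^-(\widehat X,\mathbb Z)$ has type $(1,\dots,1,2,\dots,2)$, with $g$ twos [BL, Chapter 12]. The map $\partial$ is onto: use $c-\iota c$ for paths $c$ starting at a ramification point.

Suppose $s=0$. The type is then $(2,\dots,2)$, with $g-1$ twos. The chains $c-\iota c$ show that the image of $\partial$ contains all vectors with even sum. It does not contain $a_1$. Indeed, a path from $x_1^-$ to $x_1^+$ projects to a loop with nontrivial holonomy, whereas an anti-invariant class projects to zero in homology. So the image has index two.

In both cases, passing from our coordinates to lattice periods has complex determinant of absolute value $2^g$. So the measure of [AEZ] is $4^g\nu$. Theorems A and B give

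$$\operatorname{Vol}(\mathcal Q)=2^{-k}\,4^g\cdot\frac{2(2\pi i)^{2r}}{(d-1)!}\cdot2^k\cdot2^{1-2r}\cdot2^{k-1}\ \beta\cdot\zeta.$$

Since $2r=2g-2+s$, the total power of two is $2^{k-s+3}$, as claimed.

Each cylinder lifts to two isometric cylinders, and the total area doubles. So $c_{\rm area}(M)=2c_{\rm area}(\mathcal Q)$. On a horizontal divisor, the two nodes of the cover have the same smoothing parameter as the node of the base. Hence $\delta_0=2\delta$ modulo vertical divisors, and those pair to zero with $\beta_M$ by Lemma 6.1. Therefore

$$c_{\rm area}(\mathcal Q)=\frac12\cdot\frac{-1}{4\pi^2}\cdot\frac{\beta\cdot2\delta}{\beta\cdot\zeta/2}=-\frac1{2\pi^2}\,\frac{\beta\cdot\delta}{\beta\cdot\zeta}.$$

Finally, Theorem A(3) for the $\iota$-invariant part of $H^1$ gives the formula for $L^+$. ∎

**Example.** For $\mathcal Q(2,-1^6)$, which has REL one, a computation on $\overline{\mathcal M}_{0,7}$ gives $\zeta^3\psi_1=16$ and $\zeta^2\psi_1\delta=-60$. Theorem C gives $\operatorname{Vol}=8\pi^4/3$ and $c_{\rm area}=15/(8\pi^2)$. These agree with [AEZ] and [EKZ].
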